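\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.78,centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\EE}{\mathbb E}\newcommand{\eps}{\varepsilon}
\newcommand{\he}{\mathbf e}\newcommand{\rr}{\mathsf r}
\DeclareMathOperator{\dv}{div}\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\supp}{supp}\DeclareMathOperator{\Id}{Id}

\title[Dissipative Euler flows as strong inviscid limits]{Dissipative Euler flows with prescribed energy as strong limits of unforced Navier--Stokes flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
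\begin{abstract}
We study the vanishing viscosity limit of the three-dimensional Navier--Stokes equations on the torus, with no external force. Let $e$ be any positive, continuous, nonincreasing function on $[0,1]$ which is constant near $t=0$. We construct one finite-energy initial datum, and a sequence of viscosities, along which the solutions converge strongly in $C([0,1];L^2)$ to a weak solution of the Euler equations with kinetic energy $e$. All the energy lost by the limit is dissipated by viscosity, at the prescribed times. This realizes Onsager's scenario for the inviscid limit in the energy class.
\end{abstract}
\maketitle

\section{Introduction}
On $\T^3=\R^3/\Z^3$ we consider the Cauchy problem
\begin{equation}\label{NS}\tag{NS}
\partial_tU^\nu+U^\nu\cdot\nabla U^\nu+\nabla P^\nu=\nu\Delta U^\nu,\qquad \dv U^\nu=0,\qquad U^\nu(0)=U_{\rm in}.
\end{equation}
If $U_{\rm in}\in L^2$ does not depend on $x_3$, there is a unique solution in the energy class with the same symmetry. It is smooth for $t>0$ and satisfies
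\begin{equation}\label{E}\tag{E}
\frac12\|U^\nu(t)\|_{L^2}^2+\nu\int_0^t\|\nabla U^\nu\|_{L^2}^2\,ds=\frac12\|U_{\rm in}\|_{L^2}^2 .
\end{equation}
Anomalous dissipation means that the second term does not vanish as $\nu\to0$. The explanation proposed by Onsager \cite{On} asks for more: the flows should converge to a weak solution of the Euler equations, and this solution should itself lose the dissipated energy. We prove that this happens, with an arbitrary continuous dissipation history.

\begin{theorem}\label{main}
Let $e:[0,1]\to(0,\infty)$ be continuous, nonincreasing and constant near $t=0$. There exist a divergence-free $U_{\rm in}\in L^2(\T^3)$, independent of $x_3$, and viscosities $\nu_n\to0$ with the following properties.
\begin{enumerate}
\item The solutions $U^{\nu_n}$ of \eqref{NS} converge strongly in $C([0,1];L^2(\T^3))$ to a weak solution $U$ of the unforced Euler equations.
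\item For every $t\in[0,1]$ we have $\frac12\|U(t)\|_{L^2}^2=e(t)$.
\item Uniformly in $t\in[0,1]$,
\[
\nu_n\int_0^t\int_{\T^3}|\nabla U^{\nu_n}|^2\,dx\,ds\longrightarrow e(0)-e(t).
\]
\end{enumerate}
\end{theorem}

\begin{remark}[The initial transient]
Restarting the solutions at a positive time and rescaling time, one obtains every positive continuous nonincreasing profile from smooth data that converge strongly in $L^2$.
\end{remark}

\begin{remark}[Scope]
The theorem is false in two dimensions, where strong convergence forces energy conservation \cite{LMP}. Our datum is only in $L^2$, the convergence holds along a sequence, and we prove no uniform H\"older or $L^3$ bound. Smooth data and Onsager-critical regularity are not reached here.
\end{remark}

Dissipative weak solutions of the Euler equations exist up to the Onsager threshold \cite{DS,Is}. Buckmaster and Vicol \cite{BV} obtained them as limits of weak Navier--Stokes solutions, which are not known to satisfy the energy inequality. Bru\`e and De Lellis \cite[Section 2]{BDL} pointed out the problem of obtaining even one convex integration solution as a classical vanishing viscosity limit. They proved anomalous dissipation with viscosity-dependent forces, in the $(2+\frac12)$-dimensional setting also used in \cite{JY}. They then asked whether the limit can lose its energy continuously in time \cite[Question 2.3]{BDL}.

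The closest result to ours is the answer of Johansson and Sorella \cite[Theorem 1.5]{JS}. Their forces are independent of time but depend on $\nu$, their solutions converge weakly$^*$, and the limit has Lipschitz energy. Further forced examples are given in \cite{BCCDS,Ch,CP}, and the unforced problem is listed as open in \cite{BBDM}. Theorem \ref{main} has no force, fixes the datum, prescribes the energy and gives strong convergence. The horizontal part of its limit is built by convex integration.

In a $(2+\frac12)$-dimensional flow the vertical velocity is a passive scalar. Many fields dissipate scalars anomalously \cite{DEIJ,AV,EL,JS,HR}, including weak Euler flows \cite{BSW}. Here, however, the field must solve the unforced Navier--Stokes equations, and its viscosity must equal the diffusivity. We now indicate which earlier ideas enter the proof.

\emph{Vortex dynamics.} A fast dipole carries a Reynolds stress in the convex integration scheme of Bru\`e, Colombo and Kumar \cite{BCK}. Dorsz and Glass \cite{DG} control point vortices by one rapidly moving vortex whose path is imposed from outside. Our dipole moves freely and is steered through the initial datum. Confinement of vortex cores goes back to \cite{MP}. Lemma \ref{core} combines the energy defect with a corrected distance, following the strategy of Meyer \cite{Me}. The eigenvalue shift in Section \ref{sec:dipole} is a simple relative of Wegner's estimate \cite{We}.

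\emph{Mixing.} Our cascade is of Depauw type \cite{De} and uses the halving argument of Yao and Zlato\v s \cite{YZ}. As in \cite{JS}, dissipation is detected by the fluctuation--dissipation formula of Drivas and Eyink \cite{DE}. We also use alternating sawtooth shears as in \cite{EL}, a recursive nesting in the spirit of \cite{HR}, and the two-point estimate of \cite{CDL}.

\emph{Convex integration.} Lemma \ref{waves} is a standard step with concentrated Mikado flows \cite{DaS,MS}.

\subsection*{Outline of the paper}
Section \ref{sec:not} contains preliminaries and Section \ref{sec:ideas} an overview. We prove a criterion for dissipation in Section \ref{sec:crit} and construct the mixing field in Section \ref{sec:front}. Sections \ref{sec:stab} and \ref{sec:shadow} turn approximate Euler flows into exact Navier--Stokes flows. Theorem \ref{main} is proved in Section \ref{sec:proof}.

\section{Notation and preliminaries}\label{sec:not}
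\subsection{Notation}
From now on we work on $\T^2$. Velocity fields are divergence-free and have zero mean. We write $x^\perp=(-x_2,x_1)$, $\|f\|_p=\|f\|_{L^p(\T^2)}$ and $[f]_p=\sup_{t\in[0,1]}\|f(t)\|_p$. The $C^k$ norms are taken in space and time. For a constant $\Theta$, the field $U^\nu=(u,\Theta\theta)$ solves \eqref{NS} if
\begin{align}
\partial_tu+u\cdot\nabla u+\nabla p&=\nu\Delta u,\label{NS2}\\
\partial_t\theta+u\cdot\nabla\theta&=\nu\Delta\theta.\label{AD}
\end{align}

A \emph{pair} $(v,R)$ consists of a smooth velocity field and a smooth symmetric matrix field such that $\partial_tv+\dv(v\otimes v+R)$ is a gradient. The operator $\mathcal Rf=\nabla\Delta^{-1}f+(\nabla\Delta^{-1}f)^T-(\dv\Delta^{-1}f)\Id$ inverts the divergence on mean-zero fields. It is bounded on $L^1$, and $\mathcal R\nabla^\perp$ is bounded on $L^2$. If $(v,R)$ is a pair and $\beta$ is a smooth velocity field, then
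\begin{equation}\label{pert}
(v+\beta,\ R-v\otimes\beta-\beta\otimes v-\beta\otimes\beta-\mathcal R\partial_t\beta)\quad\text{is a pair.}
\end{equation}

\subsection{Preliminaries}
Let $X_{s,t}$ be the flow of $dX=u\,dt+\sqrt{2\nu}\,dB$, with the same Brownian motion for all points, and let $X_{t,s}=X_{s,t}^{-1}$. These maps preserve measure, and $\theta(t)=\EE\,\theta(s)\circ X_{t,s}$ for $s<t$. This gives the fluctuation--dissipation formula \cite{DE}
\begin{equation}\label{FD}
\EE\|\theta(s)\circ X_{t,s}-\theta(t)\|_2^2=2\nu\int_s^t\|\nabla\theta\|_2^2 .
\end{equation}
Put $\osc(f,k)=\sup_{|z|\le k}\|f(\cdot+z)-f\|_1$. This is subadditive in $k$.

\begin{lemma}\label{disp}
If $|f|\le1$ and $\Phi,\Psi$ preserve measure, then
$\|f\circ\Phi-f\circ\Psi\|_1\le9\osc(f,k)+2|\{|\Phi-\Psi|>k\}|$.
\end{lemma}
\begin{proof}
Where $|\Phi-\Psi|\le k$, compare both values with the average of $f$ on $B(\Phi(x),k)\subset B(\Psi(x),2k)$, and integrate in $x$.
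\end{proof}

\begin{lemma}\label{fixednu}
Fix $\nu>0$. If initial velocities are bounded in $L^2$ and converge in $L^1$, the solutions of \eqref{NS2} converge in $L^2_{t,x}\cap C_tH^{-1}$. The solutions of \eqref{AD} with a common bounded datum converge in $C_tL^2$.
\end{lemma}
\begin{proof}
The first claim follows from Aubin--Lions compactness and uniqueness in two dimensions. The second follows from the energy estimate $[\theta_1-\theta_2]_2^2\le\nu^{-1}\|\theta(0)\|_\infty^2\|u_1-u_2\|^2_{L^2_{t,x}}$.
\end{proof}

A \emph{continuum} is a compact connected set. We use two classical facts.
\begin{itemize}
\item[(T1)] (Browder \cite{Br}.) Let $B\subset\R^m$ be a closed ball and $\Phi:B\times[a,b]\to B$ be continuous. Then $\{(x,s):\Phi(x,s)=x\}$ contains a continuum meeting both $\{s=a\}$ and $\{s=b\}$.
\item[(T2)] If a continuous real function $f$ on a continuum takes values $a<b$, it maps some subcontinuum onto $[a,b]$. Otherwise $f^{-1}[a,b]$ would split into two disjoint compact sets containing $f^{-1}(a)$ and $f^{-1}(b)$, and this would disconnect the continuum.
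\end{itemize}

\section{Main ideas and overview of the proof}\label{sec:ideas}
In the limit flow a front crosses the torus. Ahead of it the scalar equals $\pm1$ and is mixed at scales that vanish at the front. Behind it the scalar is zero. Convex integration in the regions where the scalar is constant turns the mixing field into an Euler flow without changing the scalar. The intermediate stages are pairs with small stress, and the following result replaces them by exact solutions.

\begin{proposition}\label{shadow}
For every $A\ge1$ there is an integer $A'\ge A$ such that the following holds for all large integers $\lambda$. Let $(v,R)$ be a pair and let $M\ge1$, $E$ be constants with
\[
\|v\|_{C^{10}}+\|R\|_{C^{10}}+M\le\lambda^A,\qquad \curl v\ge1-M,\qquad [R]_1+\sup_t\big|\|v\|_2^2-E\big|\le\lambda^{-1}.
\]
Then \eqref{NS2} with $\nu=\lambda^{-A'}$ has a smooth solution $u$ such that
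\[
\big|\|u(0)\|_2^2-E\big|\le\lambda^{-1/3},\quad [u-v]_1\le\lambda^{-A},\quad [(\curl u+M)_-]_1\le1,\quad [\curl u]_\infty\le\lambda^{A'}.
\]
\end{proposition}

To prove it we replace $\curl v+M$ by many small vortices. One very fast dipole bounces between them in a prescribed order, and its impacts supply the force $-\dv R$. Its energy is, up to a logarithm of the smallest length, the size of the stress it can carry. All parameters must therefore be powers of $\lambda$, which rules out Gronwall estimates.

The viscous length in Proposition \ref{shadow} is far below every scale of $v$, so closeness to $v$ cannot by itself give dissipation. The one-sided bound on the vorticity closes this gap. Where $\curl v$ is close to $-M$ there are few vortices, and so $\nabla u$ is close to $\nabla v$. We insert short sawtooth shears with this extremal vorticity. They stretch pairs of trajectories at all separations, including those below the viscous length.

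Finally, the data for different viscosities can be merged. The structures needed at later stages are weakly small, so by Lemma \ref{fixednu} they hardly affect the solution at viscosity $\nu_n$.

\section{A criterion for dissipation}\label{sec:crit}
Fix integers $k_*\ge100$ and $A\ge4k_*$, and numbers $0<5h\le\alpha\le1$. In this section $C,C_*$ depend only on $k_*$ and $A$, and $o(1)$ refers to an integer $\mu\to\infty$.

Let $\varphi$ be smooth, odd and $1$-periodic, with $|\varphi|\le1$, $\varphi'\le1$, $|\varphi^{(j)}|\lesssim_j\mu^j$, and $\varphi(s)=s$ for $|s|\le\frac12-\frac1\mu$. For $30\le j\le k_*$ put $\ell_j=\mu^{-j}$ and
\[
(a_j,L_j)=\begin{cases}(\alpha,h)&j=30,\\(\mu^{-20},\mu\ell_j)&30<j<k_*,\\(\mu^{-10},\mu\ell_j)&j=k_*,\end{cases}\qquad M=\frac{a_{k_*}}{\ell_{k_*}}=\mu^{k_*-10}.
\]
A horizontal or vertical \emph{pulse of order $j$} is the field
\[
a_j\xi(t)\varphi(x_2/\ell_j)e_1\qquad\text{or}\qquad-a_j\xi(t)\varphi(x_1/\ell_j)e_2
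\]
on a time interval of length at most $2L_j/a_j$. Here $0\le\xi\le1$ is compactly supported and $a_j\int\xi=L_j$. For $j<k_*$, $\xi$ is a rescaling of a fixed bump. For $j=k_*$, it equals $1$ outside the first and last fraction $\mu^{-5}$ of the interval, where it is a rescaled fixed ramp. It then vanishes on the first and last fraction $\mu^{-6}$, which we call the pauses.

A \emph{block of order $k_*$} consists of $2A+2$ consecutive pulses of order $k_*$ in alternating directions. A block of order $j<k_*$ consists of three blocks of order $j+1$, separated by one horizontal and one vertical pulse of order $j$. A \emph{test} $\beta$ is a block of order $30$. Write $\beta=\beta'+\beta''$, where $\beta'$ consists of the two pulses of order $30$. For large $\mu$ a test lasts at most $5h/\alpha$, satisfies $\int\|\beta\|_\infty dt\le Ch$, and
\begin{equation}\label{testb}
\begin{aligned}
&|\beta'|\le\alpha,&&[\mathcal R\partial_t\beta']_2=o(1),&&\|\beta'\|_{C^{21}}\le\mu^{700},\\
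&|\beta''|\le\mu^{-10},&&[\mathcal R\partial_t\beta'']_2\le\mu^{-10},&&\|\beta''\|_{C^{21}}\le\mu^{30k_*},\qquad\curl\beta''\ge-M.
\end{aligned}
\end{equation}
The exponents in \eqref{testb} do not depend on $A$. The next result says that a scalar which loses little energy during a test has little oscillation below the scale $h$.

\begin{proposition}\label{crit}
Let $\beta$ be a test on the interval $I$ and let $0\le\chi\le1$ be a fixed smooth function on $\T^2$. Let $u=V+\beta+w$ be a sum of smooth velocity fields. Suppose that for $t\in I$ we have $V=0$ on the $C_*h$-neighbourhood of $\supp\chi$, and
\[
\|w\|_1\le\mu^{-100},\qquad\|\curl w\|_\infty\le\mu^A,\qquad\big\|\big(\curl(\beta+w)+M+3M\mu^{-10}\big)_-\big\|_1\le1 .
\]
Let $\mu^{-A}\le\nu\le\mu^{-4k_*}$, let $|\theta|\le1$ solve \eqref{AD}, and put $\mathcal D=2\nu\int_I\|\nabla\theta\|_2^2$. Then for every $t\in I$
\[
\osc(\chi\theta(t),h)\le C_*\big(\mathcal D^{1/2}+h\|\nabla\chi\|_\infty\big)+o(1).
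\]
\end{proposition}

\begin{proof}
Let $X$ be the stochastic flow of $\beta+w$ and put $f_t=\chi\theta(t)$. A property holds \emph{typically} if it fails on a set of starting points and Brownian paths of measure $o(1)$.

\textbf{Step 1: trajectories.} Over an interval of length $T$, the field $w$ and the noise contribute at most $\Xi=\int|w(X)|\,dt+\sqrt{2\nu}\sup|B_t-B_s|$ to a displacement. By incompressibility the mean of $\Xi$ is at most $T\mu^{-100}+C\sqrt\nu$. During a pulse of order $j$ we have $T\le\mu^{30}\ell_j$. The coordinate across the shear moves by at most $\Xi$, and the other one deviates from the exact shear by at most $C\mu^{31}\Xi$. Thus a trajectory typically stays within $\ell_j/\mu$ of the trajectory of the pulse alone. Likewise, during a block of order $j$ it typically moves by at most $CL_j$.

In particular, a typical trajectory which starts or ends in $\supp\chi$ is also a trajectory of $u$. By \eqref{FD}, for all $s,t\in I$ in either order,
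\begin{equation}\label{inv}
\EE\|f_s\circ X_{t,s}-f_t\|_1\le C\eta,\qquad\eta:=\mathcal D^{1/2}+h\|\nabla\chi\|_\infty+o(1).
\end{equation}
Call $f$ \emph{regular at scale $k$} if $\osc(f,k)\le C\eta$, and \emph{horizontally regular} if this holds for horizontal translations. The constant will change a bounded number of times. In Steps 2 and 3 the times $s,t$ are the ends of a horizontal pulse, or lie in the adjacent pauses. Vertical pulses are treated in the same way.

\textbf{Step 2: if the pulse has order $j$ and $f_s,f_t$ are regular at scale $\ell_j$, both are horizontally regular at scale $L_j$.} Write $f=f_s$, $\ell=\ell_j$, $L=L_j$ and $S(x)=x-L\varphi(x_2/\ell)e_1$. By Step 1 and Lemma \ref{disp}, $\|f_t-f\circ S\|_1\le C\eta$. So $f$ and $f\circ S$ are both regular at scale $\ell$. Comparing their vertical translates by $z\in[0,\ell]$ gives
\[
\int\Big|f\Big(y+L\big(\varphi(\tfrac{y_2}\ell)-\varphi(\tfrac{y_2+z}\ell)\big)e_1\Big)-f(y)\Big|\,dy\le C\eta .
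\]
Averaging in $z$ replaces $(y_2+z)/\ell$ by a uniform variable $Z\in\R/\Z$. With an independent copy $Z'$, the triangle inequality on each horizontal line gives $\EE\|f(\cdot+L(\varphi(Z)-\varphi(Z'))e_1)-f\|_1\le C\eta$. The law of $\varphi(Z)-\varphi(Z')$ dominates a fixed multiple of Lebesgue measure on $[-\frac14,\frac14]$. The claim for $f_s$ follows by subadditivity, and the one for $f_t$ by symmetry.

\textbf{Step 3: if the pulse has order $k_*$ and $f_s,f_t$ are regular at a scale $k\le\ell_{k_*}/\mu$, both are horizontally regular at scale $\mu k$.} Write $\ell=\ell_{k_*}$. Let $\zeta$ be a cutoff equal to $1$ on the strips $\{\operatorname{dist}(x_2/\ell,\Z)\le\frac12-\frac3\mu\}$, supported where the pulse is affine, with $|\nabla\zeta|\le C\mu/\ell$. On its support $\curl\beta=-M\xi$. Since $|\int\zeta\curl w|\le\|\nabla\zeta\|_\infty\|w\|_1$, the one-sided hypothesis yields
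\[
\|\zeta\curl w\|_1\le CM(1-\xi+\mu^{-10}).
\]
Take $p=1+1/\log\mu$. Since $\|w\|_\infty+\|\curl w\|_\infty\le C\mu^A$, interpolation gives the same bound for the $L^p$ norms of $\curl(\zeta w)$ and $\dv(\zeta w)$. Let $g$ be the maximal function of $|\nabla(\zeta w)|$. The Calder\'on--Zygmund and maximal inequalities have constants $O(1/(p-1))$, and the pulse lasts at most $2\mu/M$. Hence
\[
\int_s^t\|g\|_1\le C\mu^{-4}\log^2\mu .
\]
Fix $z=z_2e_2$ with $|z|\le k$, and let $X,X'$ be the trajectories through $x$ and $x+z$ at time $t$. Typically they stay in one component of the above strips, and $\int(g(X)+g(X'))\le\mu^{-7/2}$. Their difference $Y$ then satisfies
\[
|\dot Y-M\xi Y_2e_1|\le C\,(g(X)+g(X'))\,|Y| .
\]
The linear shear and its inverse have norm at most $2\mu$. Gronwall's inequality in the sheared frame gives $|Y(s)-z+\mu z_2e_1|\le C\mu^3\mu^{-7/2}|z|\le k$. Apply Lemma \ref{disp} to $f_s$ and the maps $X_{t,s}(\cdot+z)$ and $X_{t,s}-\mu z_2e_1$, and use \eqref{inv} twice:
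\[
\|f_s(\cdot-\mu z_2e_1)-f_s\|_1\le C\osc(f_s,k)+\osc(f_t,k)+C\eta\le C\eta .
\]
The claim for $f_t$ is again symmetric.

\textbf{Step 4: throughout a block of order $j$, $f_t$ is regular at scale $L_j$.} By Step 1, \eqref{inv} and Lemma \ref{disp}, it suffices to prove this at one time in the block.

Let $j=k_*$. Pauses last at least $\mu^{-k_*}$ and $\mathcal D\le1$. So there are $2A+3$ times in the pauses, before, between and after the pulses, at which $\|\nabla\theta\|_2\le\mu^{(A+k_*)/2}$. At these times $f$ is regular at scale $\mu^{-A-k_*}$. Each interior time lies between a horizontal and a vertical pulse. Step 3 therefore multiplies the scale by $\mu$, at the cost of the first and the last time. After $A$ such steps, and one use of Step 2, we reach the scale $L_{k_*}$ at the middle time.

For $j<k_*$ we have $L_{j+1}=\ell_j$, so Step 2 applies to both pulses of order $j$. It gives horizontal regularity at scale $L_j$ at one end of the middle sub-block and vertical regularity at the other. By \eqref{inv} and Lemma \ref{disp}, $f$ changes by at most $C\eta$ in $L^1$ across that sub-block. This completes the induction, and the case $j=30$ is the proposition.
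\end{proof}

\section{Construction of the velocity field}\label{sec:front}
If $e$ is constant, a smooth shear flow proves Theorem \ref{main}. Otherwise put
\[
\sigma(t)=\frac{e(0)-e(t)}{e(0)-e(1)},\qquad E=2e(1),\qquad\Theta^2=2(e(0)-e(1)),
\]
and fix $t_1>0$ such that $\sigma=0$ on $[0,2t_1]$. The \emph{front} is the closed set $\{x_1=\sigma(t)\}\cup\{x_1=0\}$ in $[0,1]\times\T^2$. A point is \emph{behind} it if $0<x_1<\sigma(t)$, and \emph{ahead} of it if $\sigma(t)<x_1<1$.

\subsection{The mixing field}
Halve the unit square alternately in the two directions, obtaining $2^j$ rectangles at generation $j$. For a rectangle $Q$ with left edge $x_Q$ put $T_Q=\inf\{t:\sigma(t)>x_Q\}$. If $Q$ has generation $j\ge j_0>1/t_1$, assign to it the interval $I_Q=[T_Q-\frac1j,T_Q-\frac1{j+1}]$. During $I_Q$ the interior of $Q$ is ahead of the front, and the intervals of its children come later. Start from the $\pm1$ checkerboard of generation $j_0+1$, which has zero mean on every rectangle of generation $j_0$.

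Suppose that the scalar has zero mean on $Q$ at the start of $I_Q$. We make its mean vanish on both children as follows. In affine coordinates $y\in[-1,1]^2$ on $Q$, use the stream function $F(\|y\|_{\ell^p}^2)$, where $p$ is even, $F'\in C_c^\infty((0,1);[0,1])$ and $F(1)=0$. Where $F'=1$, all orbits have the same period, which lies in $[\pi,4]$, and the half-period map is $y\mapsto-y$. This region can fill as much of $Q$ as we like, and the speed is bounded independently of $p$ and $F$. If the integral over one child is not zero, a suitable half-period map therefore changes its sign. We stop when it vanishes, and reparametrize time by a rescaled fixed bump in $I_Q$.

The resulting field $\nabla^\perp\psi_j$ of generation $j$ is smooth, and
\begin{equation}\label{bsize}
|\nabla\psi_j|\le Cj^22^{-j/2},\qquad|\partial_t\psi_j|\le Cj^42^{-j}.
\end{equation}
Let $b_m=\sum_{j_0\le j\le m}\nabla^\perp\psi_j$ and $b=\lim b_m$. These fields vanish behind the front and for $t\le t_1$. Ahead of the front, the scalars transported by $b_m$ are locally independent of $m$ for large $m$. Behind it they tend weakly to zero. Their limit $\bar\theta$ is thus a weak solution of the transport equation with velocity $b$. It has modulus $1$ ahead of the front and vanishes behind it. So $\|\bar\theta(t)\|_2^2=1-\sigma(t)$, and $\bar\theta\in C_tL^2$.

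Let $\mathcal U$ be the open set of points $(t,x)$, not on the front, near which $\bar\theta$ is constant. Each time slice of $\mathcal U$ has full measure, since the interfaces ahead of the front are locally finite unions of smooth curves. By compactness of $[0,1]$, there are smooth cutoffs $\chi$ supported in $\mathcal U$ with $\sup_t|\{\chi(t)\ne1\}|$ arbitrarily small.

A smooth velocity field $W$ is \emph{admissible} if $\supp W\cap\{t\ge t_1\}\subset\mathcal U$. Let $\theta_W=\bar\theta$ for $t\ge t_1$, and extend it to $[0,t_1]$ by backward transport along $W$. Then $\theta_W$ is a weak solution of the transport equation with velocity $b+W$.

\begin{lemma}\label{soft}
Let $W$ be admissible and $t\in[0,1]$.
\begin{enumerate}
\item If smooth fields $u_k$ converge to $b+W$ in $L^1((0,t)\times\T^2)$ and $\nu_k\to0$, the solutions of \eqref{AD} with datum $\theta_W(0)$ converge to $\theta_W$ in $C([0,t];H^{-1})$.
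\item If admissible fields $W_k$ converge to $W$ in $L^1_{t,x}$, then $[\theta_{W_k}-\theta_W]_2\to0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For (2), uniqueness for the smooth field $W$ on $[0,t_1]$ gives weak convergence, and the norms are equal.

For (1), by compactness it suffices to show that a bounded weak solution $\vartheta$ with velocity $b+W$ and $\vartheta(t_1)=0$ vanishes. Let $\phi_m$ solve the transport equation with velocity $b_m+W$ and a smooth final value $\phi$ at time $t$. Then
\[
\int\vartheta(t)\phi=\int_{t_1}^t\!\int\vartheta\,(b-b_m)\cdot\nabla\phi_m .
\]
Suppose $(b-b_m)(s,x)\neq0$. Then $b_m(\cdot,x)=0$ at all later times. For large $m$, the point $x$ is so close to the front that $W(\cdot,x)=0$ until the front has passed it. Afterwards its trajectory stays behind the front, because $W$ vanishes near the front and $\sigma$ is nondecreasing. So the forward trajectory from $(s,x)$ is a trajectory of $W$ alone. Hence $\nabla\phi_m$ is bounded uniformly in $m$ on the open set $\{b\ne b_m\}$, and the right-hand side tends to zero.
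\end{proof}

We measure the distance from an Euler flow with squared norm $E'$ by
\[
\mathfrak d(W,E')=\lim_{m\to\infty}\inf\{[R]_1:(b_m+W,R)\text{ is a pair}\}+\sup_t\big|\|b+W\|_2^2-E'\big| .
\]
By \eqref{pert} and \eqref{bsize}, the limit exists uniformly for bounded $[W]_2$, and $\mathfrak d(0,0)\to0$ as $j_0\to\infty$.

\subsection{Reducing the stress}
\begin{lemma}\label{waves}
There are absolute constants $C_0,C$ with the following property. Let $(v,R)$ be a pair and $0\le\chi\le1$ a smooth cutoff. Suppose that $[R]_1\le\delta$, and that $\|\chi\|_2^2\ge\frac12$ and $E'-\|v\|_2^2\ge C_0\delta$ at all times. Let $L\ge2$ bound $E'$, $\delta^{-1}$ and the $C^{20}$ norms of $v,R,\chi$. Then for each integer $\lambda\ge L$ there is a pair $(v+w,R')$ with $\supp w\subset\supp\chi$ and
\[
[w]_1+[R'-(1-\chi^2)R]_1+\sup_t\big|\|v+w\|_2^2-E'\big|\le L^C\lambda^{-1},\qquad\|w\|_{C^{10}}+\|R'\|_{C^{10}}\le\lambda^C .
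\]
\end{lemma}
\begin{proof}
For $k\in\{(1,0),(1,2),(1,-2)\}$ the matrices $k^\perp\otimes k^\perp$ form a basis of the symmetric matrices, in which $\Id$ has positive coordinates. Put $s=C(|R|^2+\delta^2)^{1/2}+c(t)$ with $c\ge0$. Then $\chi^2(s\Id+R)=\sum_ka_k^2\,k^\perp\otimes k^\perp$ with smooth $a_k$ supported in $\supp\chi$. If $C_0$ is large, we can choose $c$ so that the trace has integral $E'-\|v\|_2^2$. The $C^{20}$ norms of the $a_k$ are at most $L^C$.

Fix $\psi_0\in C_c^\infty(0,1)$ with $\int\psi_0'^2=1$, and extend $\psi(y)=\lambda^{-1}\psi_0(\lambda^2y)$ periodically from $[0,1]$. Then $\|\psi'\|_{L^1}\le C/\lambda$ and $\psi'^2=1+\kappa'$, where $\kappa$ is periodic and $|\kappa|\le1$. Define
\[
w=\lambda^{-1}\sum_k\nabla^\perp\big(a_k\psi(\lambda k\cdot x)\big).
\]
Call a term small if it is $O(L^C/\lambda)$ in $L^1$. The fields $w$, $\partial_tw$ and $v\otimes w$ are small. Products of different directions are small, because $x\mapsto(k\cdot x,k'\cdot x)$ preserves measure. Thus, up to a small term,
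\[
w\otimes w=\chi^2(s\Id+R)+\sum_ka_k^2\,\kappa'(\lambda k\cdot x)\,k^\perp\otimes k^\perp .
\]
An integration by parts gives the energy estimate. Up to a small mean-zero vector field, the $k$-th summand has the same divergence as the small tensor
\[
\lambda^{-1}|k|^{-2}(k^\perp\cdot\nabla a_k^2)\,\kappa(\lambda k\cdot x)\,(k^\perp\otimes k+k\otimes k^\perp).
\]
Apply $\mathcal R$ to these vector fields, insert the result in \eqref{pert}, and absorb $\chi^2s\Id$ into the pressure.
\end{proof}

\section{Stability results}\label{sec:stab}
In this section $C$ denotes absolute constants. Let $G$ be the mean-zero solution of $-\Delta G=\delta_0-1$ on $\T^2$. Near the origin $G=-\frac1{2\pi}\log|x|+G_0$, with $G_0$ smooth and even. Point vortices with circulations $\Gamma_i$ have Hamiltonian $\mathcal H(z)=\sum_{i<j}\Gamma_i\Gamma_jG(z_i-z_j)$.

\subsection{Concentrated vortices}
Let $\phi$ be a smooth, radially nonincreasing probability density supported in the unit disc, and $\phi_\rho=\rho^{-2}\phi(\cdot/\rho)$. Given points $z_i(0)\in\R^2$, solve \eqref{NS2} with $\nu=\rho^{40}$, taking as initial vorticity the periodization of $\sum\Gamma_i\phi_\rho(\cdot-z_i(0))$ minus its mean. We call this a \emph{vortex solution}. Let $\phi_i$ solve \eqref{AD} on $\R^2$ with datum $\phi_\rho(\cdot-z_i(0))$, and let $z_i(t)$ be its barycentre. Then $\curl u$ is the periodization of $\sum\Gamma_i\phi_i$ minus $\sum\Gamma_i$, and $z(t)$ is continuous in $(t,z(0))$.

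\begin{lemma}\label{core}
There is an absolute constant $C_1$ with the following property. Suppose that $P\ge2$, that there are at most $P$ vortices, and that $P^{-1}\le|\Gamma_i|\le1$ and $\rho\le P^{-C_1}$. As long as $t\le2$ and the $z_i$ have remained $P^{-1}$-separated on $\T^2$,
\[
\int|x-z_i|^2\phi_i+|\Gamma_i\dot z_i+\nabla_i^\perp\mathcal H(z)|+|\mathcal H(z(t))-\mathcal H(z(0))|\le\rho .
\]
\end{lemma}
\begin{proof}
Put $R=\rho^{1/4}$. By continuity we may assume that each $\phi_i$ has mass at most $\rho^{20}$ outside $B(z_i,R)$, provided we improve this bound. The periodization of $\phi_i$ is at most $C\rho^{-2}$, so a part of it with mass $m$ generates a velocity and a potential bounded by $C\sqrt m/\rho$. Hence $|u|\le CP/\rho$, and the sixth central moment of $\phi_i$ is at most $(CP/\rho)^6$. The parts outside $B(z_i,R)$ thus contribute $O(\rho^5)$ to all moments, velocities and energies below.

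\textbf{Step 1: shape of the cores.} Let $\xi$ be the difference of two independent samples of $\phi_i(t)$, and let $\xi_0$ be the same for $\phi_\rho$. By the stochastic representation, $\phi_i(t)$ is an average of rearrangements of $\phi_\rho$. Riesz's inequality \cite[Theorem 3.7]{LL} says that symmetric decreasing rearrangement of $f_1,f_2\ge0$ does not decrease $\iint_{|x-y|\le s}f_1(x)f_2(y)$. Therefore
\begin{equation}\label{riesz}
\EE k(|S\xi|)\ge\EE k(|\xi_0|)\qquad\text{for all nondecreasing $k$ and all }S\in SL_2(\R).
\end{equation}
Put $D_i=\EE\log|\xi|-\EE\log|\xi_0|\ge0$. Taking $k(s)=\log\min(s,2\rho)$ gives $\mathbb P(|\xi|>3\rho)\le3D_i$.

Let $k_0(s)=\min(s^2,16\rho^2)/(32\rho^2)$ and $\Sigma=\EE[\xi\otimes\xi;\,|\xi|\le3\rho]$. Both $k_0$ and $\log-k_0$ are nondecreasing, so $\tr\Sigma=\EE|\xi_0|^2+O(\rho^2D_i)$. Next use \eqref{riesz} with $k_0$ and $S=\exp(\pm\rho B)$, where $B$ is symmetric, traceless and of norm one. This gives $|\tr(B\Sigma)|\le C(\rho^3+\rho D_i)$.

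Let $D$ be the supremum of all the $D_i$ up to the current time, and put $\epsilon=\rho^3+R^2D$. We have shown that the covariance of $\phi_i$ differs from the isotropic covariance of $\phi_\rho$ by $O(\epsilon)$. Its third absolute central moment is also $O(\epsilon)$.

\textbf{Step 2: energy.} Expand the interactions to second order about the barycentres. The self-interaction does not contribute to $\dot z_i=\int u\phi_i$, and $\nabla G$ is harmonic away from the lattice. Hence $|\Gamma_i\dot z_i+\nabla_i^\perp\mathcal H|\le P^C\epsilon$, and so $\mathcal H(z)$ varies by at most $P^C\epsilon$. Since $\Delta G$ and $\Delta G_0$ are constant,
\[
\tfrac12\|u\|_2^2=\mathcal H(z)-\frac1{4\pi}\sum_i\Gamma_i^2D_i+\text{constant}+O(P^C\epsilon).
\]
Viscosity removes at most $C\nu P^2\rho^{-2}$ of energy. Thus $D\le P^C(\rho^3+R^2D)$, which gives $D+\epsilon\le P^C\rho^3$. The three estimates follow.

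\textbf{Step 3: confinement.} Some disc of radius $3\rho$ carries all but $3D$ of the mass of $\phi_i$, and therefore so does $B(z_i,7\rho)$. The remaining mass generates a velocity $O(P^CR^2)$. Let $y=x-z_i$, and let $S_i(t)$ be the Hessian at $z_i$ of $-\Gamma_iG_0(\cdot-z_i)-\sum_{j\ne i}\Gamma_jG(\cdot-z_j)$. For $R/100\le|y|\le R$ we obtain
\[
u-\dot z_i=\frac{\Gamma_i}{2\pi}\nabla^\perp\Psi+O(P^CR^2),\qquad\Psi=\log\frac{|y|}R+\frac\pi{\Gamma_i}S_iy\cdot y .
\]
As $|S_i|+|\dot S_i|\le P^C$, we have $(\partial_t+u\cdot\nabla)\Psi=O(P^CR)$ on this annulus. Let $F$ be a smooth nondecreasing function of $\Psi+2-t/4$ which rises from $0$ to $1$ on $[0,1]$. Extend it by $0$ inside the annulus and by $1$ outside. Then $(\partial_t+u\cdot\nabla+\nu\Delta)F\le C\nu R^{-2}$. Hence $\int F\phi_i\le\rho^{30}$, which improves the assumed bound.
\end{proof}

\subsection{Bars}
Let $K$ be large and $2\le n\le K$. Let $x=(x_1,\dots,x_n)\in(\R^2)^n$ be $K^{-1}$-separated on $\T^2$, and put $\mathcal X=\bigcup_i(x_i+\Z^2)$. A \emph{bar} $b$ is a segment joining two points $x_i$ and $x_j+m$ of $\mathcal X$, up to integer translation. Its length is $L_b(x)=|x_j+m-x_i|$. The bar is \emph{free} if $L_b\le4$ and all other points of $\mathcal X$ are at distance at least $d=K^{-7}$ from it. For $F\in(\R^2)^n$ with $\sum F_i=0$ define
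\[
\|F\|_x=\min\Big\{\sum_bw_bL_b:\ F=\sum_bw_b\nabla L_b,\ w_b\ge0\Big\},
\]
where the sums run over bars of length at most $3$. We call $\sum w_bL_b$ the cost.

\begin{lemma}\label{bars}
We have $\|F\|_x\le C\sum|F_i|$. Moreover, $F$ has a representation by free bars with cost at most $3\|F\|_x$. In particular the free bars connect all the vortices.
\end{lemma}
\begin{proof}
Given $i\ne1$ and a unit vector $\he$, there is a translate of $x_1$ within $1/\sqrt2$ of $x_i-2\he$. The bar from it to $x_i$ makes an angle less than $\pi/8$ with $\he$. Using the two directions at angle $\pi/4$ from $F_i$, we produce $F_i$ at cost $C|F_i|$. The first component is then correct, because both sides have zero sum.

Given a bar $b$ of length at most $3$, minimize $\sum_k(L_{b_k}-2d)$ over chains of bars joining its endpoints. Bars have length at least $K^{-1}$, so a minimizer exists. It has at most $6K$ bars and total length at most $L_b+12Kd$. Its bars are free, since inserting a point at distance less than $d$ would lower the sum. Their directions are within $CK\sqrt d$ of the direction of $b$. Thus $\nabla L_b-\sum_k\nabla L_{b_k}$ has $\ell^1$ norm at most $CK^2\sqrt d$.

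Subdivide in this way every bar in an optimal representation of $F$. The cost grows by a factor at most $3/2$, and the remainder $F'$ satisfies $\|F'\|_x\le CK^3\sqrt d\,\|F\|_x\le\frac12\|F\|_x$. Now iterate.
\end{proof}

\subsection{Steering by a dipole}\label{sec:dipole}
Let $H$ be the Hamiltonian of $n$ vortices with equal circulation $\gamma$.

\begin{proposition}\label{steer}
There is an absolute $\epsilon_0>0$ such that the following holds for large integers $K$. Let $2\le n\le K$, $\Gamma\le1$, $K^{-1}\le\gamma\le\epsilon_0\Gamma$ and $g=\Gamma^2/2\pi$. Let $\bar x\in C^1([0,1];(\R^2)^n)$, with $\sum\bar x_i$ constant and $|\dot{\bar x}_i|\le K$. Suppose that at every time:
\begin{enumerate}
\item the points are $K^{-1}$-separated on $\T^2$, and the second coordinate of one of them is $K^{-1}$-separated modulo $1$ from those of all the others;
\item $|H(\bar x)-H(\bar x(0))|\le g$ and $\|\nabla H(\bar x)-\gamma\dot{\bar x}^\perp\|_{\bar x}\le g/6$.
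\end{enumerate}
Then there is a vortex solution with circulations $\gamma,\dots,\gamma,\Gamma,-\Gamma$ and $\rho=K^{-C_2}$, where $C_2$ is an absolute integer, such that
\[
\big|\tfrac12\|u(0)\|_2^2-H(\bar x(0))\big|\le C(g+n\gamma^2)\log K.
\]
Moreover, for each $t\in[0,1]$ there is $t'$ with $|t-t'|\le K^{-1}$ and
$\|\curl u(t')-\gamma\sum_i(\delta_{\bar x_i(t)}-1)\|_{H^{-3}}\le K^{-1}$.
\end{proposition}

\begin{proof}
Choose $\ell^{-1}$ to be a large fixed power of $K$, then $r_0$ a large fixed power of $\ell$, and then $\rho$ a large fixed power of $r_0$. The exponents in the bounds $K^C$ and $\ell^{-C}$ below do not depend on these choices. We use Lemma \ref{core} with $P=r_0^{-2}$, and its errors are absorbed in those written below. Put
\[
\rr(x)=r_0\exp\big((H(\bar x(0))-H(x))/g\big).
\]
Within distance $3\ell^{1/3}$ of the path $\bar x$ we have $r_0/3\le\rr\le3r_0$.

\textbf{Step 1: an averaged system.} Lemma \ref{bars} gives nonnegative combinations $\mathcal L^1(t,x)$ and $\mathcal L^0(t,x)$ of the lengths of the bars that are free at $\bar x(t)$, such that at $x=\bar x(t)$
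\[
g\nabla\mathcal L^1=\nabla H-\gamma\dot{\bar x}^\perp,\qquad\nabla\mathcal L^0=0,\qquad\mathcal L^0,\mathcal L^1\le\tfrac12 .
\]
For $\mathcal L^0$, give weight $1$ to each free bar, cancel the gradient by Lemma \ref{bars}, and rescale. Every free bar then has weight at least $K^{-C}$. Choosing representations of least Euclidean norm makes the weights measurable in $t$.

The matrix $B(t)=\nabla^2\mathcal L^0(t,\bar x(t))$ is at least $K^{-C}$ on $E_0=\{y:\sum y_i=0\}$. Indeed, $\nabla^2L_b(y,y)=|\nabla L_b\cdot y^\perp|^2/L_b$, and representing $y^\perp$ by free bars shows that $\max_b|\nabla L_b\cdot y^\perp|\ge K^{-C}|y|$.

By (1), some bar from $x_i$ to $x_i+e_1$ is free. Its length is identically $1$. For $s\in[0,1]$, add a multiple of this length to $\mathcal L^1+s\mathcal L^0$, so as to obtain $\mathcal L=\sum w_b(t)L_b$ with $\mathcal L(t,\bar x(t))=1$. Then $\bar x$ solves
\[
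\dot x=F(t,x):=\frac g{\gamma\,\rr(\bar x(t))}\,\nabla^\perp(\rr\mathcal L)(t,x).
\]

We claim that for some $s$ the operator $\partial_t-D_xF(t,\bar x(t))$ has a right inverse $L^\infty\to W^{1,\infty}$ of norm at most $K^C$. Since $\partial_s\mathcal L$ vanishes to second order at $\bar x$, we have $D_xF=\frac g\gamma J(S+sB)$. Here $Jy=y^\perp$, and $S(t)$ is symmetric, independent of $s$ and bounded by $K^C$. Both $S$ and $B$ annihilate the translations $E_0^\perp$, on which we simply integrate in time.

On $E_0$ consider $\mathcal A=B^{-1}(-\frac\gamma gJ\partial_t-S)$ with periodic boundary conditions. It is self-adjoint for the product $\int By\cdot y'$ and has compact resolvent. On the span of its eigenfunctions with eigenvalues in $[0,1]$ we have $\|\dot y\|_{L^2}\le K^C\|y\|_{L^2}$. The projection onto Fourier modes of size at most $K^C$ is therefore injective on this span, so its dimension is at most $K^C$. Hence some $s\in[0,1]$ is at distance at least $K^{-C}$ from the spectrum. This gives an inverse on $L^2$, and the equation gives the $W^{1,\infty}$ bound. We fix this $s$.

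Let $I_k=[k\ell,(k+1)\ell)$ for $0\le k<1/\ell$, and consider the recursion
\begin{equation}\label{rec}
X^{k+1}=X^k+\int_{I_k}F(t,X^k)\,dt+\ell\,\mathcal E_k,\qquad|\mathcal E_k|\le\ell^{1/2}.
\end{equation}
There is a continuous map $\mathcal E\mapsto\Phi(\mathcal E)$ such that $X^0=\Phi(\mathcal E)$ implies
\begin{equation}\label{tube}
|X^k-\bar x(k\ell)|\le\ell^{1/3}\qquad\text{for all }k.
\end{equation}
To see this, solve $\dot y-D_xF(t,\bar x)y=\mathcal N(y)+\mathcal E_k$ on the intervals $I_k$, where
\[
\mathcal N(y)=F\big(t,(\bar x+y)(k\ell)\big)-F(t,\bar x(t))-D_xF(t,\bar x(t))y(t).
\]
We have $|\mathcal N(0)|\le K^C\ell$. On the ball of radius $\ell^{1/3}$ in $W^{1,\infty}$, the map $\mathcal N$ into $L^\infty$ has Lipschitz constant $K^C\ell^{1/3}$. The contraction principle applies, and $X^k=(\bar x+y)(k\ell)$ solves \eqref{rec}.

\textbf{Step 2: the itinerary.} For each bar that is free at some time in $I_k$, put
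\[
n_{b,k}=1+\Big\lfloor\frac g{2\Gamma}\int_{I_k}\frac{w_b(t)}{\rr(\bar x(t))}\,dt\Big\rfloor .
\]
These bars connect the vortices. So there is a closed walk from vortex $1$ which traverses each of them $n_{b,k}$ times in each direction. It has at most $K^C\ell/r_0$ steps. Concatenate these walks into $b_1,\dots,b_N$, and append a bar from vortex $1$ that is free at time $1$. Let $k(j)$ be the index of the walk containing $b_{j+1}$, with $k(N)=1/\ell$.

Let $x$ denote the barycentres of the $n$ vortices and $z_\pm$ those of the dipole. Put
\[
q=\tfrac12(z_++z_-),\qquad p=z_+-z_-=r\he^\perp,\quad|\he|=1,\qquad c=\frac\Gamma{2\pi r},\qquad\epsilon=\frac\gamma\Gamma .
\]
Lift the itinerary to $\R^2$, and let $x',x''$ be the initial and final points of the current bar. Put $y=x''-q$ and $Y=(y\cdot\he,y\cdot\he^\perp)$. The solution is \emph{ready} for $b_{j+1}$ at time $t_j$ if
\begin{itemize}
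\item[(R1)] $(q-x')\cdot\he=\ell$, $|q-x'|\le3\ell$ and $|r/\rr(x)-1|\le\ell$;
\item[(R2)] $Y_1\ge0$ and $|Y_2|\le\ell$;
\item[(R3)] $|x-\bar x(k(j)\ell)|\le2\ell^{1/3}$.
\end{itemize}
The parameters are $(a,\varsigma)\in\mathcal P_0=\overline B(\bar x(0),\ell^{1/3})\times[-\ell,\ell]$. At $t_0=0$ we take $x=a$, $r=\rr(a)$ and $q=x'+\ell\he$, with $\he$ determined by $Y_1>0$ and $Y_2=\varsigma$.

\textbf{Step 3: motion along one bar.} Suppose the solution is ready for $b_j$ at a time $t_{j-1}\le3/2$, and that all barycentres have so far been $r_0^2$-separated. Let $r_*=\rr(x(t_{j-1}))$ and $c_*=\Gamma/(2\pi r_*)$. The estimates below are proved by continuity, under the provisional assumptions that this separation persists, $|r/r_*-1|\le1/10$, $|x-x(t_{j-1})|\le\ell^2$, and $q$ is within $5\ell$ of the bar. They improve all these assumptions.

\emph{Flight.} The direction $\he$ starts within $CK\ell$ of that of the bar, and other vortices are at distance at least $d/2$ from the bar. While $q$ is at distance at least $\ell/2$ from $\mathcal X$,
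\[
\dot q=c\he+O(\ell^{-C}),\qquad\dot p=O(\ell^{-C}r_0),\qquad\gamma\dot x=-\nabla^\perp H+O(\ell^{-C}r_0).
\]
So the dipole follows a straight line up to an error $\ell^{-C}r_0$. It reaches $Y_1=\ell$ transversally after a time $(L_{b_j}+O(\ell))/c_*$, and $Y_2$ changes by less than $\ell/100$.

\emph{Encounter.} We follow the solution from then until $Y_1=-\ell$, for a time at most $6\ell/c_*$. Let $\mathcal K(y)=y^\perp/(2\pi|y|^2)$, $\mathcal K_\pm=\mathcal K(y\mp p/2)$, $r_\pm=|y\mp p/2|$ and $Z=\mathcal K_+-\mathcal K_-$, so that $|Z|=r/(2\pi r_+r_-)$. The other vortices and the regular parts of $G$ generate a field whose $C^1$ norm near $x''$ is at most $K^C$. Thus
\begin{equation}\label{three}
\dot p=-\gamma Z+O(K^Cr_0),\qquad\dot y=\Gamma Z-c\he+\tfrac\gamma2(\mathcal K_++\mathcal K_-)+O(K^C).
\end{equation}
Let $\hat x$ be $x$ with $p/\epsilon$ added to the component of $x''$. The terms $\Gamma Z$ cancel in its derivative, and in both phases
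\begin{equation}\label{imp}
\gamma\dot{\hat x}=-\nabla^\perp H(x)+O(\ell^{-C}r_0).
\end{equation}
In particular $x$ moves by $O(K^Cr_0)$. Conservation of $\mathcal H$ from time $0$ gives
\begin{equation}\label{en}
\log(r/r_*)+\epsilon\log(r_-/r_+)=O(\ell^{-C}r_0).
\end{equation}
The main terms in \eqref{three} conserve $Q=r^2+2\epsilon\,y\cdot p$, because $\mathcal K_\pm\cdot(y\mp p/2)=0$.

If $|y|\ge4r_*$, then $r_\pm\ge3r$, and \eqref{en} gives $r=r_*(1+O(\epsilon))$. During a stay in the disc $|y|\le4r_*$ we have $\dot Q=O(K^Cr_0)$, so $Q$ changes by at most $K^C\ell r_0^2\le\epsilon r_*^2$. Hence again $r=r_*(1+O(\epsilon))$, and now \eqref{en} bounds $|\log(r_-/r_+)|$. Since $r_++r_-\ge r$, we get $r_\pm\ge r_*/C$ throughout.

Let $\vartheta$ be the angle of $\he$. From \eqref{three} and $|y|\le\max r_\pm$,
\begin{equation}\label{frame}
\dot Y=(\Gamma Z\cdot\he-c_*,\ \Gamma Z\cdot\he^\perp)+O(\epsilon c_*),\qquad\frac{r_*}\epsilon\dot\vartheta=\dot Y_1+c_*+O(\epsilon c_*).
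\end{equation}
Outside the disc $|\Gamma Z|\le c/9$, so there
\begin{equation}\label{cone}
|\dot Y+(c_*,0)|\le c_*/4
\end{equation}
if $\epsilon_0$ is small. Therefore $|Y_1|\le\ell$ and $|Y_2|\le2\ell$ during the encounter, and the line $Y_1=-\ell$ can only be crossed transversally. Write the duration of the encounter as $\tau\ell/c_*$, with $\tau=6$ if the line has not been reached. Then $\tau$ is continuous in the parameters.

If $\tau\le5$, let $t_j$ be the crossing time. Condition (R1) for $b_{j+1}$ holds at $t_j$, by \eqref{en}. Integrating \eqref{frame} shows that the dipole has turned by the angle
\begin{equation}\label{turn}
\frac{\epsilon\ell}{r_*}\big(\tau-2+O(\epsilon)\big).
\end{equation}
Let $\hat x^j$ be $x(t_j)$ with $p(t_j)/\epsilon$ added to the component of the vortex just visited. Passing from $\hat x^{j-1}$ to the variable in \eqref{imp} moves the vector $p(t_{j-1})/\epsilon$ from $x'$ to $x''$. This contributes $\epsilon^{-1}\rr\nabla^\perp L_{b_j}+O(K^C\ell r_0)$. Using \eqref{imp} and $\nabla\rr=-\rr\nabla H/g$, we obtain
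\begin{equation}\label{kick}
t_j-t_{j-1}=\frac{\Gamma\rr L_{b_j}}g+O(K^C\ell r_0),\qquad\hat x^j-\hat x^{j-1}=\frac\Gamma\gamma\nabla^\perp(\rr L_{b_j})+O(K^C\ell r_0),
\end{equation}
with the right-hand sides evaluated at $x(t_{j-1})$.

Let $\mathcal P_j'\subset\mathcal P_{j-1}$ be the compact set where $\tau\le5$ and (R2) holds for $b_{j+1}$ at $t_j$. Let $\mathcal P_j\subset\mathcal P_j'$ be the compact set where (R3) holds as well. By \eqref{kick} and $\mathcal L(t,\bar x)=1$, each completed walk lasts $\ell(1+O(K^C\ell^{1/3}))$. So $t_j\le3/2$ on $\mathcal P_j$, and the construction can be continued.

\textbf{Step 4: aiming.} Let $\mathcal C\subset\mathcal P_{j-1}$ be a continuum on which $Y_2(t_{j-1})$ takes both values $\pm\ell$. We claim that it contains a continuum in $\mathcal P_j'$ with the same property at $t_j$, for the next bar.

If $Y_2(t_{j-1})=\pm\ell$, then \eqref{cone} shows that $\tau\le3$ and that $\pm Y_2\ge\ell/4$ throughout the encounter. Suppose that $\tau<5$ on all of $\mathcal C$. The paths $Y-(0,r/2)$ then form a continuous family of paths from the right half-plane to the left one which avoid the origin. One passes above the origin and another below it, which is impossible. By (T2), $\tau$ therefore ranges exactly over $[3,5]$ on some subcontinuum.

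By (R3), the length $r_*$ and the directions of $b_j$ and $b_{j+1}$ are constant on $\mathcal C$ up to relative errors $K^C\ell^{1/3}$. Since $\epsilon\ell/r_*$ is large, \eqref{turn} shows that a continuous determination of the angle between $\he(t_j)$ and $b_{j+1}$ varies by more than $4\pi$. By (T2) we may restrict this angle to an interval $2\pi m+[-1,1]$. There the new $Y_1$ is positive, and the new $Y_2$ takes values beyond $\pm\ell$. One more use of (T2) proves the claim.

\textbf{Step 5: choice of the parameters.} Let $X^k$ be the value of $x$ at the start of the $k$-th walk, and let this walk end with $b_j$. On $\mathcal P_j'$, the point $x$ moves by $O(K^C\ell)$ during the walk. Summing \eqref{kick} and using the definition of $n_{b,k}$, we obtain \eqref{rec} with an error $\mathcal E_k$ that is continuous on $\mathcal P_j'$ and bounded by $K^C\ell$. By Tietze's theorem, extend each $\mathcal E_k$ continuously to $\mathcal P_0$ with $|\mathcal E_k|\le\ell^{1/2}$.

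By (T1), the set $\{a=\Phi(\mathcal E(a,\varsigma))\}$ contains a continuum $\mathcal C_0$ joining $\varsigma=-\ell$ to $\varsigma=\ell$. On $\mathcal C_0\cap\mathcal P_j'$, the points $X^k$ reached so far solve \eqref{rec} with $X^0=\Phi(\mathcal E)$, so they satisfy \eqref{tube}. Thus (R3) holds, and $\mathcal C_0\cap\mathcal P_j'\subset\mathcal P_j$. We can therefore apply Step 4 successively for all $j$, and $\mathcal P_N$ is not empty.

For a parameter in $\mathcal P_N$, the $k$-th walk starts at time $k\ell+O(K^C\ell^{1/3})$. The last assertion now follows from (R3), $r\le4r_0$ and Lemma \ref{core}. Finally,
\[
\tfrac12\|u(0)\|_2^2=H(a)+g\log r(0)+O\big((\Gamma^2+n\gamma^2)\log\tfrac1\rho\big),
\]
which gives the energy estimate.
\end{proof}

\section{Proof of Proposition \ref{shadow}}\label{sec:shadow}
Here $C$ may depend on $A$. We take $\eta^{-1}$ to be a large fixed power of $\lambda$, and then $N$ a large fixed power of $\eta^{-1}$. Put $\omega=\curl v$ and
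\[
B=R+(|R|^2+\lambda^{-2})^{1/2}\Id\ge0,\quad f=-\dv\big(B+\tfrac12\tr B\,\Id\big),\quad\varrho=1+\frac\omega M,\quad V=v+\frac{f^\perp}{M\varrho}.
\]
Then $v$ solves the Euler equations with force $f$, and hence $\partial_t\varrho+\dv(\varrho V)=0$. The probability density $\varrho$ lies between $\lambda^{-C}$ and $\lambda^C$. Also $\int\varrho V=0$, since $v$, $f$ and $\omega v$ have zero mean.

\textbf{Step 1: sampling.} Choose $N$ independent points with law $\varrho(0)$, and move them along $V$. With probability tending to one, the following hold for all $t\in[0,1]$, with distances taken on the torus.
\begin{itemize}
\item[(a)] The measure $\pi=N^{-1}\sum\delta_{x_i}-\varrho$ satisfies $\|\pi\|_{H^{-3}}\le N^{-1/4}$.
\item[(b)] At most $N^{3/4}$ points ever come within $N^{-3/2}$ of another point.
\item[(c)] $\sum_{i\ne j}(|x_i-x_j|+N^{-3/2})^{-6/5}\le\lambda^CN^2$.
\item[(d)] At most one pair of points has second coordinates within $N^{-5}$.
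\end{itemize}
For (a), independence and $\partial_t\pi=-\dv(V\pi)$ give $\EE\|\pi\|^2_{H^1_tH^{-3}}\le\lambda^C/N$. For (b), use a time grid of mesh $\lambda^{-C}N^{-3/2}$: the expected number of offending pairs is at most $\lambda^CN^2N^{3/2}N^{-3}$. For (d), a grid of mesh $\lambda^{-C}N^{-5}$ bounds the probability of failure by $\lambda^CN^5N^4N^{-10}$.

For (c), expand the $p$-th moment at a fixed time into multigraphs with $p$ edges. If such a graph has $m$ vertices, a spanning forest has at least $m/2$ edges. Each forest edge integrates to at most $\lambda^C$, and every other edge is at most $N^2$. So the moment is at most $C_p(\lambda^CN^2)^p$. Markov's inequality with $p$ large, on the grid used for (b), gives (c).

Fix such a sample and delete the points in (b). The remaining $n$ points satisfy (a) up to a constant factor. Give them circulation $\gamma=M/N$. By (a), their mean velocity is $O(\lambda^CN^{-1/4})$. Subtract its time integral from all the $x_i$, to obtain $\bar x$ with $\sum\bar x_i$ constant.

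\textbf{Step 2: forces.} Cut off $G$ smoothly within distance $\eta$ of the origin. This changes $G$ and $\nabla G$ by at most $C\eta^{1/10}|x|^{-6/5}$. Using (c) for this change and (a) for the smooth kernel, we find
\[
\big|H(\bar x)-\tfrac12\|v\|_2^2\big|+\sum_i\big|\nabla_iH-\gamma v^\perp(x_i)\big|\le\lambda^C\eta^{1/10}+\eta^{-C}N^{-1/4}\le\lambda^{-1}.
\]
Hence $\nabla_iH-\gamma\dot{\bar x}_i^\perp=f(x_i)/(N\varrho(x_i))$, up to errors of total size $O(\lambda^{-1})$.

Let $\psi\ge0$ be smooth, radial and supported in the unit disc, with $\int\psi z_1^2z_2^2=\frac12$. Then $\int\psi\,(Bz\cdot z)\,z\otimes z=B+\frac12\tr B\Id$. Define the symmetric nonnegative kernel
\[
\kappa(x,y)=\eta^{-4}\psi(z)\,(B(x)+B(y))z\cdot z,\qquad z=(x-y)/\eta .
\]
Taylor's formula and a direct integration give
\[
\int\kappa(x,y)(x-y)\,dy=f(x)+O(\lambda^C\eta),\qquad\iint\kappa(x,y)|x-y|^2\le C\|B\|_1\le C\lambda^{-1}.
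\]
Give the short bar between $x_i$ and $x_j$ the weight $\kappa(x_i,x_j)|x_i-x_j|/(N^2\varrho(x_i)\varrho(x_j))$. By (a), these bars cost $O(\lambda^{-1})$. They produce the forces $f(x_i)/(N\varrho(x_i))$ up to errors of total size $O(\lambda^{-1})$. The remaining force has zero sum, so Lemma \ref{bars} gives $\|\nabla H-\gamma\dot{\bar x}^\perp\|_{\bar x}\le C\lambda^{-1}$.

\textbf{Step 3: conclusion.} Proposition \ref{steer} applies with $K=N^5$ and $g=\lambda^{-1/2}$. The viscosity $\rho^{40}$ is a fixed power $\lambda^{-A'}$, and the error in the initial energy is $O(\lambda^{-1/2}\log\lambda)$. The maximum principle bounds $\curl u$. Since $n\gamma\le M$ and the only negative vortex has mass $\Gamma\le1$, we have $[(\curl u+M)_-]_1\le1$.

Both $u$ and $v$ are $\lambda^C$-Lipschitz in time with values in $H^{-3}$. So (a) and Proposition \ref{steer} give $\|u-v\|_{H^{-3}}\le\lambda^CN^{-1/4}$ on $[0,1]$. Also $\|\curl(u-v)\|_1\le\lambda^C$. Mollification at scale $s=N^{-1/20}$ yields
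\[
\|u-v\|_1\le Cs^{1/2}\|\curl(u-v)\|_1+Cs^{-3}\|u-v\|_{H^{-3}}\le\lambda^{-A}.\qquad\qed
\]

\section{Proof of Theorem \ref{main}}\label{sec:proof}
\subsection{Approximation at one viscosity}
\begin{proposition}\label{approx}
For each $\eps>0$ there is $\alpha=\alpha(\eps,E)>0$ with the following property. Let $W$ be admissible, with $\mathfrak d(W,E')\le\alpha$ for some $E'\le E$. Then there is a smooth solution $u$ of \eqref{NS2} such that the solution $\theta$ of \eqref{AD} with datum $\theta_W(0)$ satisfies
\[
\|u(0)-W(0)\|_2+[u-b-W]_1+[\theta-\theta_W]_1\le\eps .
\]
Moreover, $\nu$ and $\|u(0)-W(0)\|_1$ can be taken arbitrarily small.
\end{proposition}

\begin{proof}
\textbf{Step 1: realizing tests.} Fix a large $m$ and put $V=b_m+W$. Fix finitely many tests with speed $\alpha$, on disjoint time intervals after $t_1$, and denote their sum by $\beta=\beta'+\beta''$. We let $\mu\to\infty$.

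By \eqref{pert} and \eqref{testb}, $V+\beta'$ belongs to a pair whose stress and energy error are at most $C_E\alpha$, and whose $C^{20}$ norms are at most $\mu^{2000}$. Apply Lemma \ref{waves} with $\chi=1$, target $E''=E'+(C_0+1)C_E\alpha$, and $\lambda$ a large absolute power of $\mu$. We get $w'$ such that $[w']_1$, the new stress and the new energy error are at most $\mu^{-200}$. The $C^{10}$ norms are at most $\mu^{k_*-21}$ for an absolute integer $k_*\ge100$, which we use in the definition of the tests.

Now add $\beta''$. By \eqref{testb}, the field $v=V+\beta+w'$ satisfies the hypotheses of Proposition \ref{shadow} with $\lambda=\mu$, exponent $100k_*$, energy $E''$ and vorticity constant $M+2M\mu^{-10}$. Let $u$ be the resulting solution. The integer $A'$ is absolute, and we define the tests with $A=A'+1$. This is not circular, since the exponents in \eqref{testb} do not depend on $A$.

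The field $w=u-V-\beta$ satisfies the three bounds in Proposition \ref{crit}, whose constant $C_*$ is now absolute. Moreover $\|u(0)-W(0)\|_1\to0$, and hence
\[
\|u(0)-W(0)\|_2^2=E''-\|W(0)\|_2^2+o(1)\le C_E'\alpha .
\]
Also $[u-b-W]_1\le2\alpha$. We fix $\alpha$ so that these two terms contribute at most $\eps/2$.

\textbf{Step 2: placing the tests.} Choose a small $\delta$, with $1/\delta$ an integer, such that $W=0$ within horizontal distance $6\delta$ of the front for $t\ge t_1$. Let $\chi_i(x_1)$ be a smooth partition of unity with $\supp\chi_i\subset[(i-3)\delta,(i-1)\delta]$. For $4\le i<1/\delta$ put $I_i=\{t:i\delta<\sigma(t)<(i+1)\delta\}$. For $t\in I_i$, the fields $b_m$, $b$, $W$ and the scalar $\theta_W$ vanish within distance $\delta$ of $\supp\chi_i$.

Take $J\ge C_*^2\delta^{-4}$ and choose $J$ times in each $I_i$. List all these times as $s_1<\dots<s_P$. At $s_p$ we start a test with length parameter $h_p$. Then
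\begin{equation}\label{before}
\int_0^{s_p}\|u-b-W\|_1\le C\sum_{p'<p}h_{p'}+[b-b_m]_1+o(1),
\end{equation}
and the same bound, with the full sum, holds on $[0,1]$.

Choose $h_P,h_{P-1},\dots,h_1$ small, in this order, then $m$ large, and finally $\mu$ large. We require that the tests be disjoint and lie in their intervals $I_i$, and that $C_*h_p(1+\|\nabla\chi_i\|_\infty)\le\delta^2$. The right-hand side of \eqref{before} involves only parameters chosen after $h_p$. By Lemma \ref{soft}(1), we can thus also arrange that the average of $\chi_i\theta(s_p)$ over discs of radius $h_p$ has $L^1$ norm at most $\delta^2$ whenever $s_p\in I_i$.

The total dissipation of $\theta$ is at most $1$. So each $I_i$ contains a test with $\mathcal D\le1/J$. At its starting time $t_i^*$, Proposition \ref{crit} gives
\begin{equation}\label{wipe}
\|\chi_i\theta(t_i^*)\|_1\le4\delta^2 .
\end{equation}

\textbf{Step 3: the scalar.} Put $\zeta_i=\sum_{4\le j\le i}\chi_j$, which equals $1$ for $2\delta\le x_1\le(i-2)\delta$. While $i\delta\le\sigma(t)\le(i+2)\delta$, the field $b+W$ vanishes on $\supp\nabla\zeta_i$. Since $|\theta|$ is a subsolution of \eqref{AD}, at such times
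\[
\frac d{dt}\int\zeta_i|\theta|\le\|\nabla\zeta_i\|_\infty\|u-b-W\|_1+\nu\|\Delta\zeta_i\|_\infty .
\]
By \eqref{before}, we may assume that the right-hand side has time integral at most $\delta^2$. Induction on $i$ and \eqref{wipe} give $\int\zeta_i|\theta(t)|\le5i\delta^2$ whenever $t\ge t_i^*$ and $\sigma(t)\le(i+2)\delta$. If $\sigma(t)\ge5\delta$, apply this with $(i+1)\delta\le\sigma(t)\le(i+2)\delta$. We conclude that at all times the integral of $|\theta|$ behind the front is at most $11\delta$.

Ahead of the front $|\theta|\le1=|\theta_W|$. So the integral of $|\theta-\theta_W|$ over that region equals $\int\theta_W(\theta_W-\theta)$. The set $\{\theta_W(t)\}$ is compact in $L^2$. By Lemma \ref{soft}(1) and \eqref{before}, we may assume that this integral is at most $\delta$ for all $t$. It remains to take $12\delta\le\eps/2$.
\end{proof}

\subsection{One datum for all the viscosities}
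Put $E_n=(1-4^{-n})E$, and let $c>0$ be a small absolute constant. We construct admissible fields $W_n$ such that
\begin{equation}\label{ind}
\mathfrak d(W_n,E_n)\le c\,4^{-n}E .
\end{equation}
Take $W_0=0$, with $j_0$ so large that \eqref{ind} holds. Given $W_n$, fix $\eps\le2^{-n}$, small compared with $c\,4^{-n}E$. Let $\alpha\le\eps$ be given by Proposition \ref{approx}.

First apply Lemma \ref{waves} to $b_m+W_n$, with $m$ large and target $E_{n+1}$. The energy gap is large enough if $c$ is small. Take the cutoff supported in $\mathcal U$ and equal to $1$ outside a set with small time slices. We obtain an admissible $W'_n$ with $\mathfrak d(W_n',E_{n+1})\le\alpha$ and with $[W_n'-W_n]_1$ as small as we like. Expanding the energy then gives $[W_n'-W_n]_2\le C2^{-n}\sqrt E$.

Next let $(u_n,\theta_n)$, with viscosity $\nu_n\le2^{-n}$, be given by Proposition \ref{approx} for $W'_n$. Fix once and for all a smooth function $\xi(t)$ supported in $[0,t_1)$ with $\xi(0)=1$, and put
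\[
W_{n+1}=W_n'+\xi(t)\big(u_n(0)-W_n'(0)\big).
\]
This field is admissible, and $W_{n+1}(0)=u_n(0)$. By \eqref{pert}, $\mathfrak d(W_{n+1},E_{n+1})\le C_E\eps$. So \eqref{ind} holds at level $n+1$.

Both increments are arbitrarily small in $[\,\cdot\,]_1$, and all the fields stay in a fixed ball of $C_tL^2$. We use this freedom in two ways. By Lemma \ref{soft}(2), we arrange that each increment changes $\theta_W$ by at most $2^{-n}$ in $C_tL^2$. By Lemma \ref{fixednu}, we arrange that adding all the increments after stage $n$ to the datum $u_n(0)$ changes $(u_n,\theta_n)$ by at most $2^{-n}$ in $C_tH^{-1}\times C_tL^2$.

Then $b+W_n\to v$ and $\theta_{W_n}\to\theta$ in $C_tL^2$. By \eqref{ind}, $v$ is a weak solution of the two-dimensional Euler equations with $\|v(t)\|_2^2=E$. The scalar $\theta$ is a weak solution of the transport equation with velocity $v$, and $\|\theta(t)\|_2^2=1-\sigma(t)$. Thus $U=(v,\Theta\theta)$ is a weak solution of the Euler equations on $\T^3$, and
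\[
\tfrac12\|U(t)\|_{L^2}^2=e(1)+(e(0)-e(1))(1-\sigma(t))=e(t).
\]

Let $U_{\rm in}=U(0)$ and write $U^{\nu_n}=(u^{\nu_n},\Theta\theta^{\nu_n})$. By the choices above, and since \eqref{AD} contracts $L^2$, we have $\theta^{\nu_n}\to\theta$ in $C_tL^2$ and $u^{\nu_n}\to v$ in $C_tH^{-1}$. The energy inequality gives $\|u^{\nu_n}(t)\|_2^2\le E=\|v(t)\|_2^2$, and therefore
\[
\|u^{\nu_n}(t)-v(t)\|_2^2\le2\int v(t)\cdot\big(v(t)-u^{\nu_n}(t)\big).
\]
The right-hand side tends to zero uniformly in $t$, because $\{v(t)\}$ is compact in $L^2$. This proves (1) and (2), and (3) follows from \eqref{E}. \qed

\end{document}
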